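\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb CP}
\newcommand{\OP}{\mathbb OP^2}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\tT}{\widetilde T}

\title{On the Converse of the Witten Rigidity Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

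\begin{document}
\maketitle

\begin{abstract}
In every even dimension at least six, we determine all Dirac operators twisted by
representations of the spin group which are rigid for every circle action. They are generated
by Witten's operators and the Euler characteristic operator. For operators given by one formula
in all dimensions, we also prove the converses of Liu's rigidity and vanishing theorems for loop
group representations of any level, and of the vanishing theorems for String and String$^c$
manifolds.
\end{abstract}

\section{Introduction}

An elliptic operator commuting with a circle action is called rigid if its equivariant index is a
constant character. Atiyah and Hirzebruch \cite{AH} showed that the Dirac operator $D$ of a spin
manifold $M$ is rigid. Witten \cite{W1} raised the same question for $D\otimes TM$, and
Landweber-Stong \cite{LS} searched for further rigid twists. In \cite{W2}, Witten obtained two
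infinite series of candidates from the loop space of $M$.

The rigidity of these series was established by Taubes \cite{T}, Bott-Taubes \cite{BT} and Liu
\cite{Liu2}. Under an anomaly cancelation condition, Liu \cite{Liu1} attached a series of rigid
operators to every positive energy representation of the loop group of $\Spin(2p)$, and showed that
the indices vanish when the anomaly is negative. Chen-Han-Zhang \cite{CHZ} found such a series on
String$^c$ manifolds. Family versions in equivariant $K$-theory are due to Liu-Ma-Zhang
\cite{LMZ1,LMZ2} and Yu-Liu \cite{YL}. More series are constructed in \cite{HLZ,GLW1,GLW2}.

All these works prove that certain operators are rigid. It is natural to ask whether there are
others, that is, whether the loop space accounts for all rigidity. The closest result known to us is
Ochanine's theorem \cite{O1,O2} (see also \cite[Chapter 4]{HBJ}) that a \emph{genus} which is rigid on
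spin manifolds is elliptic. There one starts from a multiplicative characteristic class and solves a
functional equation for one power series. The symbol of an arbitrary twisted Dirac operator is not
multiplicative. Nor can it be recovered from characteristic numbers, since the representation ring of
$\Spin(2n)$ has infinite rank.

Our aim is to answer this question. We prove the following.
\begin{enumerate}[(1)]
\item For every $n\geq3$, the virtual representations $R$ of $\Spin(2n)$ such that $D\otimes R$ is
always rigid form a free abelian group with an explicit basis. The basis consists of Witten's
coefficients, suitably normalized, and the two half-spin representations (Theorem \ref{main1}).
For $n\geq4$, exactly five irreducible representations are rigid (Corollary \ref{irr}).
\item Consider operators built from $TM$ and a spin bundle $V$ of rank $2p\geq 8$ by a formula
independent of $\dim M$. If such an operator is rigid whenever the anomaly cancels at level $\ell$,
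then it is a linear combination of Witten's operators and of those which Liu attached to the loop
group representations of level $\ell$ (Theorem \ref{main2}).
\item In the same sense, the known vanishing theorems for String and String$^c$ manifolds hold for no
further operators (Theorem \ref{main3}).
\end{enumerate}
Thus the theta functions and the loop group characters in the rigidity theorems are forced by the
finite dimensional problem. Some restriction like the one in (3) is needed, because in each fixed
dimension there are additional vanishing operators on String manifolds (Remark \ref{fixeddim}).
We do not treat almost complex manifolds.

The test manifolds in our proofs are familiar from the theory of genera. Bundles of complex projective
spaces were used by Ochanine \cite{O1}, and the Cayley plane by Dessai \cite{D} and McTague \cite{McT}.
We read each Fourier coefficient of the fixed point formula on these manifolds as a linear equation
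for the unknown operator. The leading terms of these equations already determine the solutions.

The plan is the following. Section \ref{sec2} contains the main results and deduces them from three
intermediate results, Theorems \ref{cp3}, \ref{cayley} and \ref{cpm}. These are proved in
Section \ref{sec3}.

\section{Converse rigidity and vanishing theorems}\label{sec2}

Section \ref{sec2.1} fixes the notation and recalls the theorems whose converses we prove. The main
results are stated in Section \ref{sec2.2} and the intermediate ones in Section \ref{sec2.3}.
Sections \ref{sec2.4} and \ref{sec2.5} derive the former from the latter.

\subsection{The Witten type operators}\label{sec2.1}

All manifolds are smooth, closed and of even dimension. Group actions need not be effective. They are
assumed to lift to the given spin or Spin$^c$ structures, whose Dirac operator is denoted by $D$.
We write $\ind(M,R)$ for the equivariant index of $D\otimes R$.

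Let $\tT=TM\otimes\C-\dim M$, and let $S^\pm$ be the half-spinor bundles of a spin manifold $M$. Set
\begin{equation}\label{series}
\begin{split}
\Theta&=\bigotimes_{j\geq1}\sym_{q^j}(\tT)=\sum_{k\geq0}\Theta_kq^k,\\
A&=\bigotimes_{j\geq1}\sym_{q^{2j}}(\tT)\otimes\bigotimes_{j\geq1}\Lambda_{q^{2j-1}}(\tT)
=\sum_{k\geq0}A_kq^k,\\
B&=(S^++S^-)\otimes\bigotimes_{j\geq1}\sym_{q^j}(\tT)\otimes\bigotimes_{j\geq1}\Lambda_{q^j}(\tT)
=\sum_{k\geq0}B_kq^k.
\end{split}
\end{equation}
If $\dim M=2n$, we view the coefficients as elements of the representation ring $R(\Spin(2n))$.
Since $\sym_t\otimes\Lambda_{-t}=1$, the element $B_k$ is divisible by $2$ for $k\geq1$.

We identify $R\in R(\Spin(2n))$ with its character $R(z_1,\dots,z_n)$, and put
\begin{equation}
f_R(z)=R(z)\prod_{i=1}^n(z_i^{1/2}-z_i^{-1/2})^{-1}.
\end{equation}
Suppose that a torus acts on $M$ with isolated fixed points. Let $w_1(x),\dots,w_n(x)$ be the weights
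at the fixed point $x$, with signs compatible with the orientation. With a suitable convention for the
grading of $D$, the Atiyah-Bott formula (cf. \cite{AH,BT}) reads
\begin{equation}\label{AB}
\ind(M,R)=\sum_xf_R\bigl(e^{w_1(x)},\dots,e^{w_n(x)}\bigr),\qquad (e^w)^{1/2}=e^{w/2}.
\end{equation}

Let $u$ generate $H^2(BS^1,\Z)$. We consider three kinds of $S^1$-manifolds with \emph{anomaly}
$e\in\Z$. The equations are in $H^4_{S^1}(M,\Z)$.
\begin{enumerate}[(a)]
\item $M$ is spin and $-\frac12p_1(TM)_{S^1}=e\,u^2$.
\item $M$ is spin, $V$ is an equivariant spin bundle of rank $2p$, and
$\frac12p_1(\ell V-TM)_{S^1}=e\,u^2$. Here $p$ and the level $\ell\geq1$ are fixed.
\item $M$ is Spin$^c$ with associated line bundle $L$, and $\frac12p_1(3L-TM)_{S^1}=e\,u^2$.
\end{enumerate}
Conditions (a) and (c) are the equivariant String and String$^c$ conditions.

In case (b), let $E=\bigoplus_{k\geq0}E_k$, $E_0\neq0$, be an irreducible positive energy
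representation of level $\ell$ of the loop group of $\Spin(2p)$, graded by energy. Each $E_k$ is a
representation of $\Spin(2p)$, so it defines a bundle $E_k(V)$. Put $E(V)=\sum_kE_k(V)q^k$.
In case (c), put
\begin{equation}\label{Q12}
\begin{split}
Q_1(L)&=\Lambda_1(\overline L)\otimes\bigotimes_{j\geq1}\Bigl(\Lambda_{q^j}(L+\overline L)\otimes
\Lambda_{-q^{j-1/2}}(L+\overline L)\otimes\Lambda_{q^{j-1/2}}(L+\overline L)\Bigr),\\
Q_2(L)&=\Lambda_{-1}(\overline L)\otimes\bigotimes_{j\geq1}\Bigl(\Lambda_{-q^j}(L+\overline L)\otimes
\Lambda_{q^{j-1/2}}(2L+2\overline L)\Bigr).
\end{split}
\end{equation}

\begin{thm}[The rigidity and vanishing theorems]\label{known}\
\begin{enumerate}[\rm(i)]
\item On a spin $S^1$-manifold, all the operators $D\otimes A_k$ and $D\otimes B_k$ are rigid.
\item Twist $D$ by a coefficient of $\Theta$ in case {\rm(a)}, of $\Theta\otimes E(V)$ in case
{\rm(b)}, or of $\Theta\otimes Q_i(L)$, $i=1,2$, in case {\rm(c)}. The resulting operator is rigid if
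$e=0$, and its equivariant index is zero if $e<0$.
\end{enumerate}
\end{thm}

For (i) see \cite{T,BT,Liu2}. Cases (a) and (b) of (ii) are in \cite[Theorem 1 and Section 3]{Liu1}.
For $Q_1$ see \cite[Theorem 3.2]{CHZ} and \cite[Corollary 2.4]{YL}. For $Q_2$ take $N=1$, $i=4$,
$W=L$ and $V=L_{\mathbb R}\oplus L_{\mathbb R}$ in \cite[Theorem 2.1]{LMZ2}. Recall also that
$D\otimes(S^+-S^-)$ is rigid, its index being the Euler characteristic up to sign.

\subsection{Statement of the main results}\label{sec2.2}

For $n\geq3$, let $K$ be the canonical bundle of $(\CP^1)^{n-3}$, and let
\begin{equation}
Z_n=P(K^{-1}\oplus\C^3)\longrightarrow(\CP^1)^{n-3}
\end{equation}
be the associated $\CP^3$-bundle. Its first Chern class is even, so $Z_n$ is a spin manifold of
dimension $2n$.

\begin{thm}\label{main1}
Let $n\geq3$ and $R\in R(\Spin(2n))$. The following are equivalent.
\begin{enumerate}[\rm(i)]
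\item $D\otimes R$ is rigid on every spin $S^1$-manifold of dimension $2n$.
\item $D\otimes R$ is rigid for all circle actions on the two manifolds $S^{2n}$ and $Z_n$.
\item $R$ is an integral linear combination of
\begin{equation}\label{basis}
S^+,\qquad S^-,\qquad A_k\quad(k\geq0),\qquad\tfrac12B_k\quad(k\geq1).
\end{equation}
\end{enumerate}
Moreover, the elements \eqref{basis} are linearly independent.
\end{thm}

\begin{cor}\label{irr}
Let $n\geq4$. The irreducible representations of $\Spin(2n)$ which satisfy these conditions are
$\C$, $TM\otimes\C$, $\Lambda^2TM\otimes\C$, $S^+$ and $S^-$.
\end{cor}

\begin{rem}
By \cite{LMZ1}, the operators $D\otimes A_k$ and $D\otimes B_k$ are rigid for families on the
equivariant $K$-theory level. So is the Euler characteristic operator. Hence the numerical
condition (ii) implies that $D\otimes2R$ is rigid on the equivariant $K$-theory level for all families
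of spin manifolds of dimension $2n$.
\end{rem}

We turn to manifolds with anomaly. Let
\[
\cP=\Q[\psi_1,\psi_2,\dots]
\]
be a polynomial ring. On a manifold $M$ we interpret $\psi_k$ as the Adams operation $\psi^k(\tT)$.
By Newton's identities, $\cP$ consists of all rational polynomials in the exterior powers of $\tT$.
Let $\cW\subset\cP$ be the $\Q$-span of the $\Theta_k$, and $\cA\subset\cP$ that of the $A_k$.

In cases (a), (b) and (c), we twist $D$ by an element $R$ of
\[
\cP,\qquad\cP\otimes R(\Spin(2p)),\qquad\cP[L,L^{-1}],
\]
respectively. We say that $R$ has the \emph{rigidity property} if $\ind(M,R)$ is constant for all
manifolds with $e=0$, of all even dimensions. It has the \emph{vanishing property} if $\ind(M,R)=0$
for all manifolds with $e<0$.

\begin{thm}\label{main2}
In case {\rm(b)}, let $p\geq4$ and $\ell\geq1$. Let $\cL$ be the $\Q$-span of the coefficients of the
series $\Theta\otimes E(V)$, where $E$ runs over the irreducible positive energy representations of
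level $\ell$.
\begin{enumerate}[\rm(i)]
\item $R$ has the rigidity property if and only if $R\in\cL+\cA$.
\item $R$ has the vanishing property if and only if $R\in\cL$.
\end{enumerate}
\end{thm}

\begin{thm}\label{main3}\
\begin{enumerate}[\rm(i)]
\item In case {\rm(a)}, $R$ has the vanishing property if and only if $R\in\cW$.
\item In case {\rm(c)}, $R$ has the vanishing property if and only if it is a rational linear
combination of coefficients of $\Theta\otimes Q_1(L)$ and $\Theta\otimes Q_2(L)$. In particular, the
vanishing property implies the rigidity property.
\end{enumerate}
\end{thm}

\subsection{Three intermediate results}\label{sec2.3}

For $R\in R(\Spin(2n))$, set $R^\sigma(z)=R(z_1,\dots,z_{n-1},z_n^{-1})$. Every $R$ is the sum of a
\emph{tensor part}, with exponents in $\Z^n$, and a \emph{spinor part}, with exponents in
$(\Z+\frac12)^n$. We attach an index set $J$ and a function $b_0$ to each type:
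\[
\begin{array}{lll}
\text{tensor type:}&J=\{\frac12,\frac32,\frac52,\dots\},&b_0(z)=(z^{1/2}-z^{-1/2})^{-1},\\[3pt]
\text{spinor type:}&J=\{1,2,3,\dots\},&b_0(z)=\frac12(z+1)/(z-1).
\end{array}
\]
For $k\in J$, put $b_k(z)=z^k-z^{-k}$. Then $(z^{1/2}-z^{-1/2})b_k$ is invariant under
$z\mapsto z^{-1}$ and has leading term $z^{k+1/2}$. For $k=0$ this product is $1$ in the tensor case
and $\frac12(z^{1/2}+z^{-1/2})$ in the spinor case.

Suppose that $R$ is of one type and that $R^\sigma=R$. Then $R$ is invariant under all permutations
and inversions of the $z_i$. Hence there is a unique finite expansion
\begin{equation}\label{expand}
f_R(z)=\sum_{k\in(J\cup\{0\})^n}c(k)\,b_{k_1}(z_1)\cdots b_{k_n}(z_n),
\end{equation}
with $c$ symmetric. By the description of the leading terms,
\begin{equation}\label{integ}
c(k)\in\Z\ \text{ in the tensor case},\qquad c(k)\in2^{\#\{i\,:\,k_i=0\}}\Z\ \text{ in the spinor case}.
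\end{equation}
We call $k_1+\dots+k_n$ the \emph{height} of $k$. The height of $R\neq0$ is the largest height of a
$k$ with $c(k)\neq0$.

\begin{thm}\label{cp3}
Let $n\geq3$ and $R^\sigma=R$, and suppose that $D\otimes R$ is rigid for all circle actions on $Z_n$.
Suppose that the tensor part or the spinor part of $R$ is nonzero, of height $h$. Then the
coefficients $c(k)$ of this part have the same value for all $k$ of height $h$.
\end{thm}

The second result concerns the Cayley plane $\OP=F_4/\Spin(9)$ with its $F_4$-action. It is a
counterpart for operators of McTague's description \cite{McT} of the genera which are multiplicative
in Cayley plane bundles. Write $\partial_k=\partial/\partial\psi_k$.

\begin{thm}\label{cayley}
Let $\cV\subset\cP$ be a linear subspace which is stable under all $\partial_k$.
\begin{enumerate}[\rm(i)]
\item If $\ind(\OP,R)=0$ for all $R\in\cV$, then $\cV\subset\cW$.
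\item If $\ind(\OP,R)$ is constant for all $R\in\cV$, then $\cV\subset\cW+\cA$.
\end{enumerate}
\end{thm}

Let $\cM$ be the space of linear forms $\lambda:\Q[[q]]\to\Q$ which vanish on $q^N\Q[[q]]$ for some
$N$. Such a form is a finite combination of coefficient maps, so it can be applied to power series with
coefficients in any $\Q$-vector space. For $g\in\Q[[q]]$, define $g\lambda\in\cM$ by
$(g\lambda)(g')=\lambda(gg')$. Multiplication by $q$ maps $\cM$ onto itself.

Let $H$ be the hyperplane bundle of $\CP^{m-1}$, with its natural $SU(m)$-action. For $R\in\cP$ and
$j\in\Z+\frac m2$, let $I_j(R)$ be the equivariant index of the Dolbeault operator twisted by
$R\otimes H^{j-m/2}$. For even $m$, this is $\ind(\CP^{m-1},R\otimes H^j)$. The center of $SU(m)$ acts
trivially on $\CP^{m-1}$ and faithfully on $H$. Hence
\begin{equation}\label{center}
I_j(R)\text{ has central character }j-\tfrac m2\in\Z/m\Z.
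\end{equation}

\begin{thm}\label{cpm}
Let $m\geq3$, and let $a\in\Z+\frac m2$ with $|a|\leq\frac m2$. Let $\lambda_j\in\cM$, for
$j\in a+m\Z$, be almost all zero. Suppose that
\[
\sum_j(g\lambda_j)\bigl(I_j(\Theta)\bigr)=0\qquad\text{for all }g\in\Q[[q]].
\]
Then $\lambda_{a+ms}=(-1)^{ms}q^{as+ms^2/2}\lambda_a$ for all $s\in\Z$.
\end{thm}

Note that $as+ms^2/2$ is a nonnegative integer.

\subsection{A proof of Theorem \ref{main1}}\label{sec2.4}

The implication (iii)$\Rightarrow$(i) follows from Theorem \ref{known}, because
$2S^\pm=B_0\pm(S^+-S^-)$. The implication (i)$\Rightarrow$(ii) is trivial.

We next find the top terms of $A_k$ and $B_k$. The character of $A$ is $\prod_ia(z_i)$, where $a(1)=1$.
So we can write
\[
a(z)=1+\sum_{t\geq1}a_t(q)(z^t-2+z^{-t}).
\]
The lowest power of $q$ accompanying $z^t$ comes from $(1+qz)/(1-q^2z)$. Thus
$a_t=q^{2t-1}+O(q^{2t})$. In the tensor case, $b_0\cdot(z^t-2+z^{-t})=\sum_{k\in J,\,k<t}b_k$. Hence
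\[
b_0\,a=b_0+\sum_{k\in J}\bigl(q^{2k}+O(q^{2k+1})\bigr)b_k.
\]
Similarly $f_B=2^n\prod_ib_0(z_i)a(z_i)$, where now $a_t=2q^t+O(q^{t+1})$ comes from $(1+qz)/(1-qz)$.
In the spinor case, $b_0\cdot(z^t-2+z^{-t})=\frac12b_t+\sum_{k\in J,\,k<t}b_k$. Hence
$b_0\,a=b_0+\sum_{k\in J}(q^k+O(q^{k+1}))b_k$. We conclude that
\begin{equation}\label{top}
\begin{split}
&A_{2h}\text{ has height }h,\text{ and }c(k)=1\text{ for all }k\text{ of height }h;\\
&B_h\text{ has height }h,\text{ and }c(k)=2^n\text{ for all }k\text{ of height }h.
\end{split}
\end{equation}
So the $A_k$ and $B_k$ are linearly independent. They are fixed by $\sigma$ and $S^+-S^-$ is not.
This gives the independence of \eqref{basis}.

Now assume (ii). A character of a torus which is constant on every circle is constant. Apply
\eqref{AB} to the standard action of the maximal torus of $\Spin(2n)$ on $S^{2n}$. It shows that
$(R-R^\sigma)/(S^+-S^-)$ is an integer. After subtracting an integral multiple of $S^+$, we may assume
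that $R^\sigma=R$.

Suppose that the tensor part of $R$ is nonzero, of height $h$. By Theorem \ref{cp3} and \eqref{integ},
all its coefficients of height $h$ equal one integer $c$. By \eqref{top}, subtracting $cA_{2h}$ kills
this part or lowers its height. Condition (ii) is preserved. After finitely many steps the tensor part
is zero.

Suppose next that the spinor part is nonzero, of height $h$. Taking $k=(h,0,\dots,0)$ in \eqref{integ},
we see that the common value of its top coefficients is divisible by $2^{n-1}$ if $h\geq1$, and by
$2^n$ if $h=0$. We can therefore remove these coefficients by subtracting an integral multiple of
$\frac12B_h$, or of $B_0=S^++S^-$. Induction on $h$ gives (iii). \qed

\begin{proof}[Proof of Corollary \ref{irr}]
We have $A_0=1$, $A_1=\tT$ and $A_2=\Lambda^2\tT+\tT$. So the five representations are rigid.
Let $R$ be irreducible, rigid and different from $\C$ and $S^\pm$. Since $R-R^\sigma$ is a multiple of
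$S^+-S^-$, we get $R=R^\sigma$. Hence the highest weight $\gamma$ of $R$ has integer entries
$\gamma_1\geq\dots\geq\gamma_n=0$.

Index the coefficients in \eqref{expand} by $\nu\in\Z_{\geq0}^n$, where $\nu_i=k_i+\frac12$ if $k_i>0$
and $\nu_i=0$ otherwise. For the componentwise order, the support of $c$ and the set of weights of $R$
in $\Z_{\geq0}^n$ have the same maximal elements. Thus $c(\gamma)\neq0$, and every $\nu$ in the support
of $c$ satisfies
\begin{equation}\label{bounds}
\nu_i\leq\gamma_1,\qquad\sum\nu_i\leq\sum\gamma_i.
\end{equation}
Let $h>0$ be the height of $R$. By Theorem \ref{cp3}, every $\nu$ of height $h$ satisfies
\eqref{bounds}. One such $\nu$ is $(h+\frac12,0,\dots,0)$ or $(h,1,0,\dots,0)$. So $h\leq\gamma_1$.

As $\gamma$ has height at most $h$, it is $(\gamma_1,0,\dots,0)$ or $(\gamma_1,1,0,\dots,0)$. In the
first case $h=\gamma_1$ would contradict \eqref{bounds}. So in both cases $\gamma$ has height exactly
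$h$. If $\gamma_1\geq2$, replace the entry $\gamma_1$ and two zero entries by $\gamma_1-1,1,1$.
This preserves the height and increases the sum of the entries, contradicting \eqref{bounds}.
Hence $\gamma_1=1$.
\end{proof}

\subsection{Proofs of Theorems \ref{main2} and \ref{main3}}\label{sec2.5}

The ``if'' parts follow from Theorem \ref{known}. In any of the three cases, let $\cN$ be the space of
all $R$ with the rigidity property, or the space of all $R$ with the vanishing property.

\begin{lem}\label{stable}
The space $\cN$ is stable under all $\partial_k$.
\end{lem}

\begin{proof}
We first show that for $0\neq P\in\cP$ there is a String manifold $Y$ with $\ind(Y,P)\neq0$.
Let $s_i$ be the sum of the $2i$-th powers of the Pontryagin roots. Then
$\ch\psi_k=\sum_{i\geq1}2k^{2i}s_i/(2i)!$. Modulo $s_1$ these linear forms are linearly independent, by
the Vandermonde determinant. Hence $\widehat A\cdot\ch P\neq0$ in $\Q[[s_2,s_3,\dots]]$. By the
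Pontryagin-Thom theorem, rational String bordism is dual to
$H^*(B\mathrm{String},\Q)=\Q[s_2,s_3,\dots]$. This gives $Y$.

If $Y$ is String and carries the trivial action, then $M\times Y$ has the same anomaly as $M$.
The $\psi_k$ are additive under products. Taylor's formula, with multi-indices $\beta$, gives
\[
\ind(M\times Y,R)=\sum_\beta\ind(M,\partial^\beta R)\,\ind(Y,\psi^\beta/\beta!).
\]
Suppose that a character of $S^1$ has multiplicity zero on the left for all $Y$. By the first
paragraph, it has multiplicity zero in each $\ind(M,\partial^\beta R)$.
\end{proof}

Both $\Theta$ and $A$ are exponentials of linear forms in the $\psi_k$, and
\begin{equation}\label{d1}
\partial_1\Theta=\frac q{1-q}\,\Theta,\qquad\partial_1A=\frac q{1-q}\,A.
\end{equation}
In particular $\Theta_k$ has degree $k$ in $\psi_1$, so $\lambda\mapsto\lambda(\Theta)$ is an
isomorphism $\cM\to\cW$. The operator $\partial_1$ is locally nilpotent. By Lemma \ref{stable}, for
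every $g\in\Q[[q]]$,
\begin{equation}\label{module}
g\bigl(\partial_1(1+\partial_1)^{-1}\bigr)\text{ preserves }\cN
\text{ and sends }\lambda(\Theta)\text{ to }(g\lambda)(\Theta).
\end{equation}

We will use actions of a torus $T$ on manifolds with torsion free cohomology concentrated in even
degrees. For these actions, twice the anomaly class will be the pullback of a quadratic form
$\omega\in H^4(BT,\Z)$. An integral vector $\xi\in\mathrm{Lie}(T)$ then defines a circle action with
anomaly $\omega(\xi)/2$.

\begin{lem}\label{torus}
In this situation the following hold.
\begin{enumerate}[\rm(i)]
\item If $\omega$ takes a negative value and $R$ has the vanishing property, then the $T$-equivariant
index is zero.
\item If $\omega$ is nondegenerate and indefinite, $\dim T\geq5$, and $R$ has the rigidity property,
then the $T$-equivariant index is constant.
\end{enumerate}
\end{lem}

\begin{proof}
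Outside finitely many hyperplanes, $\xi$ takes distinct values on $0$ and on the nonzero weights of the
index. In (i), there is such an integral $\xi$ in the open cone $\omega<0$. In (ii), $\omega$ has a
nontrivial rational zero by Meyer's theorem \cite[Chapter IV]{Se}. The cone $\omega=0$ is irreducible
and lies in no hyperplane, and its rational points are Zariski dense by stereographic projection.
So there is such an integral $\xi$ with $\omega(\xi)=0$.
\end{proof}

The manifold $\OP$ is $7$-connected. Its equivariant class $p_1$ for the maximal torus of $F_4$ is
therefore the pullback of a quadratic form. This form is the sum of the squares of the weights at a
fixed point, and it is positive definite.

On $\CP^{m-1}$, let $x$ be the equivariant first Chern class of $H$ for the maximal torus of $SU(m)$.
The stable tangent bundle has Chern roots $x+v_1,\dots,x+v_m$, where the $v_i$ are weights with
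$\sum v_i=0$. Hence
\begin{equation}\label{p1cp}
p_1(T\CP^{m-1})=mx^2+\sum v_i^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main3}]
Part (i) follows from Lemmas \ref{stable} and \ref{torus}, and Theorem \ref{cayley}(i).

For (ii), write $R\in\cN$ as $\sum_jR_jL^{j-1/2}$, with $j\in\Z+\frac12$ and $R_j\in\cP$. Take $M=\OP$,
and let $L$ be the trivial bundle on which an additional circle acts with weight $2$. By
Lemma \ref{torus}, $\ind(\OP,R_j)=0$ for each $j$. The space $\{R_j:R\in\cN\}$ is stable under all
$\partial_k$. By Theorem \ref{cayley}(i), $R_j=\lambda_j(\Theta)$ for some $\lambda_j\in\cM$.

Now take $M=\CP^2$ and $L=H$. By \eqref{p1cp}, $\omega=-\sum v_i^2$. Hence $\sum_jI_j(R_j)=0$.
By \eqref{center} and \eqref{module}, Theorem \ref{cpm} applies with $m=3$ and
$a=-\frac12,\frac12,\frac32$. It gives
\[
R=\sum_a\lambda_a\bigl(\Theta\,F_a(L)\bigr),\qquad
F_a(y)=\sum_{s\in\Z}(-1)^sq^{as+3s^2/2}y^{a+3s-1/2}.
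\]
The three series $F_a$ form a $\Q[[q]]$-basis of the solutions in $\Q[y^{\pm1}][[q]]$ of
\[
F(qy)=-q^{-2}y^{-3}F(y).
\]
Their values at $q=0$ are $y^{-1}$, $1$ and $y-y^{-2}$.

Write $Q_2=Q_2'+q^{1/2}Q_2''$, where $Q_2'$ and $Q_2''$ involve only integral powers of $q$. By
\eqref{Q12}, the series $Q_1$, $Q_2'$ and $Q_2''$ solve the same equation. Their values at $q=0$ are
$1+y^{-1}$, $1-y^{-1}$ and $2(1-y^{-1})(y+y^{-1})$. These are linearly independent, so $Q_1$, $Q_2'$,
$Q_2''$ form another basis. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We treat (i) and (ii) together. Let $T_V$ be the maximal torus of $\Spin(2p)$. Its lattice of
cocharacters is $\Gamma=\{d\in\Z^p:\sum d_i\text{ even}\}$, its weight lattice is the dual lattice
$\Gamma^*$, and the roots are the $\alpha\in\Gamma$ with $|\alpha|^2=2$. Let $W$ be the Weyl group.

\medskip
\emph{Step 1: a description of $\cL$.}
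Let $C$ be the set of dominant weights $\mu$ with $\mu\cdot\alpha\leq\ell$ for all roots $\alpha$.
We use the following standard facts \cite[Chapters 6 and 12]{Kac}. The set $C$ meets each orbit of
$W\ltimes\ell\Gamma$ in $\Gamma^*$ exactly once, in a shortest vector. The representations $E$ are
indexed by the highest weight of $E_0$, which runs over $C$. Their characters are invariant under the
affine Weyl group. They are therefore $\Q[[q]]$-linear combinations of the series
\[
\vartheta_\mu=\sum_{\nu\in W\mu+\ell\Gamma}q^{(|\nu|^2-|\mu|^2)/2\ell}e^\nu,\qquad\mu\in C.
\]
At $q=0$ the transition matrix is unitriangular for the dominance order. So it is invertible over
$\Q[[q]]$, and $\cL$ is spanned by the elements $\lambda(\Theta\vartheta_\mu)$ with $\lambda\in\cM$ and
$\mu\in C$.

\medskip
\emph{Step 2: the Cayley plane.}
Write $R\in\cN$ as $\sum_{\mu\in\Gamma^*}R_\mu e^\mu$ with $R_\mu\in\cP$. Take $M=\OP$, and let $V$ be
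the trivial bundle with the standard action of an additional torus $T_V$. The form $\omega$ is
nondegenerate, with $p$ positive and $4$ negative squares. The index is $\sum_\mu\ind(\OP,R_\mu)e^\mu$.
By Lemmas \ref{stable} and \ref{torus} and Theorem \ref{cayley},
\[
R_\mu=\lambda_\mu(\Theta)\quad\text{with }\lambda_\mu\in\cM,\qquad\text{for }\mu\neq0.
\]
Moreover, $R_0\in\cW+\cA$ in part (i), and $R_0\in\cW$ in part (ii).

\medskip
\emph{Step 3: projective spaces.}
Let $d\in\Gamma$ be such that the even number $m=\ell|d|^2$ is at least $4$. On $\CP^{m-1}$, let $V$ be
associated to the circle bundle of $H$ through $d:S^1\to T_V$. Besides the maximal torus of $SU(m)$, let
the subtorus $T_d\subset T_V$ with Lie algebra $d^\perp$ act on the fibers of $V$. For $v\in d^\perp$
we have $p_1(V)=|d|^2x^2+|v|^2$. By \eqref{p1cp}, $\omega=\ell|v|^2-\sum v_i^2$. So Lemma \ref{torus}
applies, and
\[
\sum_\nu I_{\nu\cdot d}(R_\nu)\,e^\nu|_{T_d}\quad\text{is constant}.
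\]
Decompose this sum under $T_d$ and the center of $SU(m)$. By \eqref{center}, the terms $\mu$ and $\nu$
lie in the same component if and only if $\nu-\mu\in\Q d$ and $(\nu-\mu)\cdot d\in m\Z$. This means
that $\nu\in\mu+\ell\Z d$.

Suppose that
\begin{equation}\label{star}
\mu\notin\tfrac\ell2\Z d.
\end{equation}
Then $0\notin\mu+\ell\Z d$. Also, $T_d$ or the center acts nontrivially on the component of $\mu$, so
this component vanishes. By \eqref{module} and Theorem \ref{cpm},
\begin{equation}\label{line}
\lambda_\mu=q^{(|\mu|^2-|\nu|^2)/2\ell}\lambda_\nu,\qquad
\text{where }\nu\text{ is any shortest vector in }\mu+\ell\Z d.
\end{equation}

\medskip
\emph{Step 4: elimination of $V$.}
For each $\mu\in C\setminus\{0\}$, subtract $\lambda_\mu(\Theta\vartheta_\mu)$ from $R$. The roots form
one $W$-orbit, so $\lambda_{\ell\alpha}$ does not depend on the root $\alpha$. Choose $\lambda\in\cM$
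with $q^\ell\lambda=\lambda_{\ell\alpha}$, and subtract $\lambda(\Theta\vartheta_0)$. As
$\cL\subset\cN$, the new $R$ is still in $\cN$. It has $\lambda_\mu=0$ if $0\neq\mu\in WC$ or if $\mu$
is $\ell$ times a root. We claim that $\lambda_\mu=0$ for all other $\mu\neq0$ too.

Let $\ell\geq2$. We use induction on $|\mu|$. As $\mu\notin WC$, there is a root $\alpha$ with
$\mu\cdot\alpha>\ell$. If $\mu\notin\frac\ell2\Z\alpha$, take $d=\alpha$. Otherwise $\mu=t\alpha$ with
$t\geq3\ell/2$, and we take for $d$ a root with $d\cdot\alpha=1$. In both cases \eqref{star} holds and
$\mu\cdot d>\ell$. Thus $\mu-\ell d$ is shorter than $\mu$, and \eqref{line} gives $\lambda_\mu=0$.

Let $\ell=1$. Let $O$ be the set of shortest nonzero vectors in $\mu+\Gamma$. It is the set of roots,
the set of weights of the standard representation, or the set of weights of a half-spin representation.
Hence $\lambda_\nu=0$ for $\nu\in O$. We may assume that $\mu\notin O$, so that
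$|\mu|^2\geq|\nu|^2+2$ for $\nu\in O$.

The elements of $O$ add up to zero, so some $\nu\in O$ satisfies $\mu\cdot\nu\leq0$. If this $\nu$ is
proportional to $\mu$, replace it by an element $\nu'\neq\pm\nu$ of $O$ with $\nu\cdot\nu'\geq0$.
Such an element exists; for a half-spin weight, change two signs and use $p\geq4$. So we may assume
that $\mu\cdot\nu\leq0$ and that $\mu$ and $\nu$ are linearly independent. Then $d=\mu-\nu$ satisfies
\eqref{star} and $|d|^2>2$. By \eqref{line}, $\lambda_\mu=0$. This proves the claim.

\medskip
\emph{Step 5: the remaining term.}
Now $R=R_0$. In part (i) we subtract an element of $\cA\subset\cN$. By Step 2 we may then assume, in
both parts, that $R=\lambda(\Theta)$. In the situation of Step 3, $I_0(R)$ is constant and has a
nontrivial central character, so it is zero. Apply \eqref{module} and Theorem \ref{cpm} with $a=0$,
$\lambda_0=\lambda$ and $\lambda_j=0$ for $j\neq0$. We get $q^{m/2}\lambda=0$.

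If $\ell\geq2$, take $d$ to be a root. Then $q^\ell\lambda=0$. Since
$\vartheta_0\equiv1\bmod q^\ell$, we obtain $R=\lambda(\Theta\vartheta_0)\in\cL$.

If $\ell=1$, take $|d|^2=4$. Then $R=r_0+r_1\psi_1$ with $r_0,r_1\in\Q$. This lies in $\cA$, which
finishes (i). For (ii), note that $1\in\cL$. Take $M=\mathbb HP^2$ with the maximal torus of $Sp(3)$,
and let $V$ be the tautological quaternionic line bundle plus a trivial bundle. At the $i$-th fixed
point, $TM$ has weights $v_j\pm v_i$ for $j\neq i$, and $p_1(V)=2v_i^2$. Hence
$\omega=-2(v_1^2+v_2^2+v_3^2)$, and the index of $D\otimes R$ vanishes.

In dimension $8$ the signature is $24\widehat A(M)-\ind(M,TM\otimes\C)$. The manifold $\mathbb HP^2$ has
signature $1$ and $\widehat A=0$, so $\ind(\mathbb HP^2,\psi_1)=-1$. Thus $r_1=0$ and $R\in\cL$.
\end{proof}

\section{Proofs of Theorems \ref{cp3}, \ref{cayley} and \ref{cpm}}\label{sec3}

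Sections \ref{sec3.1}--\ref{sec3.3} treat the three test manifolds in turn. Section \ref{sec3.4}
explains the role of the hypotheses on the dimension.

\subsection{A proof of Theorem \ref{cp3}}\label{sec3.1}

Put $s=n-3$ and $y=(y_1,\dots,y_s)$, and consider
\[
G(t,y)=\sum_{i=1}^4f_R\bigl((t_j/t_i)_{j\neq i},\,y_1,\dots,y_s\bigr).
\]
We regard the square roots of the $t_i$ and $y_r$ as the variables. In the region
$|t_1|>|t_2|>|t_3|>|t_4|$, $|y_r|=1$, $y_r\neq1$, there is a Laurent expansion
\[
G(t,y)=\sum_\kappa G_\kappa(y)\,t^\kappa,\qquad\kappa=(\kappa_1,\dots,\kappa_4),\quad\sum\kappa_i=0.
\]
The tensor part of $R$ contributes the terms with $\kappa\in(\Z+\frac12)^4$, and the spinor part those
with $\kappa\in\Z^4$.

Let $y$ act on $Z_n$ through the rotations of $(\CP^1)^s$, and let $t$ act by scaling the four summands
of $K^{-1}\oplus\C^3$. The fixed points of the base are indexed by $\delta\in\{\pm1\}^s$. At the point
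$\delta$, the tangent space has characters $y_r^{\delta_r}$, and $K^{-1}$ has character
$y^\delta=\prod_ry_r^{\delta_r}$. The function $f_R$ changes sign when one variable is inverted. So
\eqref{AB} gives
\[
\ind(Z_n,R)=\sum_\delta\delta_1\cdots\delta_s\,G(t_1y^\delta,t_2,t_3,t_4,y)
=\sum_\kappa t^\kappa\,G_\kappa(y)\prod_{r=1}^s(y_r^{\kappa_1}-y_r^{-\kappa_1}).
\]
This index is constant. Therefore
\begin{equation}\label{Gk}
G_\kappa=0\qquad\text{whenever }\kappa_1\neq0.
\end{equation}

From now on we consider one of the two parts of $R$. Introduce indeterminates $x_k$ of height $k$, for
$k\in J\cup\{0\}$. We regard $c$ as the linear form on homogeneous polynomials of degree $n$ given by
$c(x_{k_1}\cdots x_{k_n})=c(k_1,\dots,k_n)$. Then \eqref{expand} becomes
\[
f_R=c\bigl(\varphi(z_1)\cdots\varphi(z_n)\bigr),\qquad\varphi(z)=\sum_{k\in J\cup\{0\}}x_kb_k(z).
\]
Let $k$ run over $\Z+\frac12$ in the tensor case and over $\Z$ in the spinor case. Expanding $b_0$ in a
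geometric series, we find
\[
\varphi(z)=\sum_kU(k)z^k\quad(|z|>1),\qquad\varphi(z)=\sum_k\bigl(U(k)-x_0\bigr)z^k\quad(|z|<1),
\]
where
\[
U(k)=x_k\quad(k>0),\qquad U(0)=\tfrac12x_0,\qquad U(k)=x_0-x_{-k}\quad(k<0).
\]
Hence the coefficient of $t^\kappa$ in $\sum_i\prod_{j\neq i}\varphi(t_j/t_i)$ is the cubic polynomial
\[
P_\kappa=\sum_{i=1}^4\ \prod_{j<i}U(\kappa_j)\prod_{j>i}\bigl(U(\kappa_j)-x_0\bigr).
\]
After multiplication by $x_0$ this sum telescopes. Since $U(k)-x_0=-U(-k)$, we obtain
\begin{equation}\label{telescope}
x_0P_\kappa=\prod_{j=1}^4U(\kappa_j)-\prod_{j=1}^4U(-\kappa_j).
\end{equation}
We have $G_\kappa=c(P_\kappa\,\varphi(y_1)\cdots\varphi(y_s))$, and the $b_k$ are linearly independent.
By \eqref{Gk}, $c$ vanishes on all multiples of $P_\kappa$ of degree $n$, provided that
$\kappa_1\neq0$.

The terms of lowest height in $P_\kappa$ can be read off from \eqref{telescope}. For $i,j,k,l\in J$
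they are as follows:
\[
\begin{array}{ll}
\kappa=(i,j,k,-i-j-k):&x_ix_jx_k-x_0^2x_{i+j+k},\\[3pt]
\kappa=(i,j,-k,-l),\ i+j=k+l:&x_0x_ix_j-x_0x_kx_l,\\[3pt]
\kappa=(i,j,-i-j,0),\text{ spinor case only}:\quad&\frac12(x_0x_ix_j-x_0^2x_{i+j}).
\end{array}
\]
In each line, all other terms of $P_\kappa$ have greater height than the two monomials shown. But $c$
vanishes on monomials of height greater than $h$. So, on monomials of height $h$, the value of $c$ is
unchanged when one monomial of a line, occurring as a factor, is replaced by the other.

Call a factor $x_k$ with $k>0$ positive. By the first line, every monomial of height $h$ can be changed
into one with at most two positive factors. As $n\geq3$, such a monomial contains $x_0$. By the second
line, $c$ has the same value on all monomials of height $h$ with exactly two positive factors.

There is at most one monomial of height $h$ with fewer than two positive factors. If $h=0$, it is the
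only monomial of that height. Let $h>0$. In the tensor case, the number of positive factors is
congruent to $2h$ modulo $2$, so one and two positive factors do not both occur. In the spinor case,
the third line relates them. This proves Theorem \ref{cp3}. \qed

\subsection{A proof of Theorem \ref{cayley}}\label{sec3.2}

The roots of $F_4$ are the roots $\pm e_i$, $\pm e_i\pm e_j$ of $\Spin(9)$, together with the sixteen
vectors $w=\frac12(\pm1,\pm1,\pm1,\pm1)$. The latter are the weights of $T\OP\otimes\C$ at the base
point. Thus $\psi_k$ has character $\sum_we^{kw}-16$. The half sums of positive roots of $F_4$ and of
$\Spin(9)$ are
\[
\rho=\tfrac12(11,5,3,1),\qquad\rho'=\tfrac12(7,5,3,1).
\]
Let $\mathrm{Alt}$ be the alternating sum over the Weyl group of $F_4$. By \eqref{AB} and the Weyl
denominator formula, we have Bott's formula \cite{Bott}
\[
\ind(\OP,R)=\pm\,\mathrm{Alt}(R\,e^{\rho'})/\mathrm{Alt}(e^\rho).
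\]
Call a weight $\nu$ \emph{regular} if $\nu+\rho'$ is orthogonal to no root of $F_4$, and put
$N(\nu)=|2\nu+2\rho'|^2$. A term $e^\nu$ of $R$ contributes zero unless $\nu$ is regular. A regular
term contributes, up to sign, an irreducible character. This character determines $N(\nu)$, and it is
trivial only if $N(\nu)=|2\rho|^2=156$.

Suppose that $N$ attains its maximum over the regular weights occurring in $R$ at only one weight.
Then $\ind(\OP,R)$ is nonzero, and it is nonconstant if this maximum exceeds $156$. We apply this
twice.

\medskip
\emph{Linear polynomials.}
The weights $0$ and $\frac k2(1,1,1,1)$ are not regular, since adding $\rho'$ gives a vector orthogonal
to $(1,-1,-1,1)$. Among the other weights of $\psi_k$, the function $N$ is largest exactly at
$\nu_k=\frac k2(1,1,1,-1)$. We have
\[
2\nu_k+2\rho'=(k+7,\,k+5,\,k+3,\,1-k),\qquad N(\nu_k)=4k^2+28k+84.
\]
Let $k\geq2$. The four entries have distinct nonzero absolute values. The numbers
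$(k+7)\pm(k+5)\pm(k+3)\pm(k-1)$ are
\[
4k+14,\quad2k+16,\quad2k+8,\quad2k+4,\quad10,\quad6,\quad-2,\quad-2k.
\]
None is zero, so $\nu_k$ is regular. The values $N(\nu_k)=156,204,260,\dots$ increase with $k$. Hence a
polynomial of degree one in $\psi_2,\psi_3,\dots$ has nonzero index. Its index is nonconstant unless it
lies in $\Q+\Q\psi_2$.

\medskip
\emph{A quadratic polynomial.}
Let $R=\psi_2^2-\psi_4+P$, where $P$ has degree at most one in $\psi_2,\psi_3,\dots$. Each weight of
$\psi_2^2-\psi_4$ is a weight of $\psi_2$, or a vector in $\{0,\pm2\}^4$ with a zero entry. Among
these, $N$ is largest exactly at $\nu=(2,2,2,0)$, which has multiplicity $2$. Here
$2\nu+2\rho'=(11,9,7,1)$. So $\nu$ is regular and $N(\nu)=252$, which lies strictly between $N(\nu_3)$
and $N(\nu_4)$. Whatever $P$ is, the maximum of $N$ over the regular weights of $R$ is thus attained
only once, and is at least $252$. So $\ind(\OP,R)$ is not constant.

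\medskip
Put $\cV'=\cW$ in part (i), and $\cV'=\cW+\cA$ in part (ii). The space $\cV'$ is stable under all
$\partial_k$, and it satisfies the hypothesis on the index by Theorem \ref{known}. So we may assume
that $\cV'\subset\cV$. Let
\[
\mathcal K=\cV\cap\ker\partial_1\subset\Q[\psi_2,\psi_3,\dots].
\]
This space is stable under differentiation.

In part (i), $\mathcal K$ has no element of degree one. Hence $\mathcal K=\Q\subset\cV'$.

In part (ii), the elements of $\mathcal K$ of degree at most one lie in $\Q+\Q\psi_2$. If $\mathcal K$
had an element of higher degree, it would have one of degree two. The first derivatives of that element
lie in $\Q+\Q\psi_2$, so its quadratic part is a multiple of $\psi_2^2$. We have just excluded this.
Thus $\mathcal K\subset\Q+\Q\psi_2$. Since
\[
\Theta_2-A_2=(\sym^2\tT+\tT)-(\Lambda^2\tT+\tT)=\psi_2,
\]
we again have $\mathcal K\subset\cV'$.

Finally, $\partial_1\cV'=\cV'$ by \eqref{d1}. We show that every $R\in\cV$ lies in $\cV'$ by induction
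on its degree in $\psi_1$. By induction $\partial_1R\in\cV'$, so $\partial_1R=\partial_1R'$ for some
$R'\in\cV'$. Then $R-R'\in\mathcal K\subset\cV'$. This proves Theorem \ref{cayley}. \qed

\subsection{A proof of Theorem \ref{cpm}}\label{sec3.3}

We first check that the asserted formula gives a solution. This is the residue argument of Landweber
and Stong for complete intersections (cf. \cite[pp.~87--88]{HBJ}). For $0<q<1$, set
\[
\theta(z)=(z^{1/2}-z^{-1/2})\prod_{k\geq1}\frac{(1-q^kz)(1-q^kz^{-1})}{(1-q^k)^2},\qquad
\vartheta(z)=\sum_{s\in\Z}(-1)^{ms}q^{as+ms^2/2}z^{a+ms}.
\]
These functions satisfy
\[
\theta(qz)=-q^{-1/2}z^{-1}\theta(z),\qquad\vartheta(qz)=(-1)^mq^{-m/2}z^{-m}\vartheta(z).
\]
Let $t_i=e^{v_i}$ be generic, with $\sum v_i=0$. Then $\vartheta(z)/\prod_k\theta(zt_k)$ is single
valued and defines a meromorphic function on the elliptic curve $\C^*/q^{\Z}$. Its poles are simple and
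lie at the points $t_i^{-1}$. The residue theorem and the fixed point formula give, respectively,
\[
\sum_i\frac{\vartheta(t_i^{-1})}{\prod_{k\neq i}\theta(t_k/t_i)}=0,\qquad
I_j(\Theta)=\sum_i\frac{t_i^{-j}}{\prod_{k\neq i}\theta(t_k/t_i)}.
\]
Therefore
\[
\sum_{s\in\Z}(-1)^{ms}q^{as+ms^2/2}I_{a+ms}(\Theta)=0.
\]

Put $\lambda'_{a+ms}=\lambda_{a+ms}-(-1)^{ms}q^{as+ms^2/2}\lambda_a$. These forms are almost all zero,
they satisfy the hypothesis of the theorem, and $\lambda'_a=0$. Suppose that they are not all zero.
Let $N$ be the largest integer such that $\lambda'_j(q^N)\neq0$ for some $j$. Taking $g=q^N$, we get a
nontrivial relation
\begin{equation}\label{rel}
\sum_{j\in a+m\Z,\ j\neq a}\lambda'_j(q^N)\,I_j(1)=0.
\end{equation}
Every $j$ in this sum satisfies $|j|\geq m/2$, and at most one of $\pm m/2$ occurs.

Let $U=H^0(\CP^{m-1},H)$. Then $I_j(1)=\sym^{j-m/2}U$ for $j\geq m/2$. By Serre duality,
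$I_j(1)=(-1)^{m-1}\sym^{-j-m/2}U^*$ for $j\leq-m/2$. As $m\geq3$, the representations in \eqref{rel}
are pairwise nonisomorphic irreducible representations of $SU(m)$. This contradiction proves
Theorem \ref{cpm}. \qed

\subsection{The hypotheses on the dimension}\label{sec3.4}

\begin{rem}
Theorem \ref{main1} fails for $n=2$, where every $R$ with $R^\sigma=R$ is rigid.

To see this, consider a nontrivial circle action on a connected spin $4$-manifold, and divide by its
kernel. Let $N(a,b)$ be the signed number of isolated fixed points with positive weights $\{a,b\}$.
Suppose that $N(a,b)\neq0$ with $a>b$ and with $a$ maximal. The surfaces fixed by $\Z/a$ are orientable
\cite[Lemma 10.1]{BT}, and their self-intersection numbers are even. So they pair each fixed point with
oriented weights $(a,\beta)$ with one with oriented weights $(a,\beta')$, where
$\beta'\equiv-\beta\bmod2a$. It follows that
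\[
\sum_{\beta\equiv b\bmod2a}\mathrm{sgn}(\beta)\,N(a,|\beta|)=0.
\]
By the maximality of $a$, only $\beta=b$ contributes, which is a contradiction.

So only $N(1,1)$ can be nonzero. It equals the signature, which is $-8\widehat A=0$ by \cite{AH}. The
localization formula for $\int_M1=0$ then shows that the self-intersection numbers of the fixed
surfaces add up to zero. If $R^\sigma=R$, the fixed point formula for $\ind(M,R)$ is linear in this sum
and in the $N(a,b)$. Hence $\ind(M,R)=0$. On the other hand, the computation of top terms in
Section \ref{sec2.4} shows that the element with $f_R=b_{3/2}(z_1)b_{3/2}(z_2)$ is not a combination of
the elements \eqref{basis}.
\end{rem}

\begin{rem}\label{fixeddim}
Theorem \ref{main3}(i) has no analogue in a single dimension $2n\geq4$. Let
\[
\Pi=\prod(1-z^\nu)\in R(\Spin(2n)),
\]
the product being over all $\nu\in\Z^n$ with $0<\max|\nu_i|\leq4n$. This character is nonzero, and it
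vanishes for $z_2=\dots=z_n=1$. Under this substitution $\Theta_k$ has degree $k$ in $z_1$. So $\Pi$ is
not a combination of the $\Theta_k$. We claim that nevertheless $\ind(M,\Pi)=0$ for every $M$ of
dimension $2n$ in case (a).

On a fixed component of positive dimension, the equivariant Chern character of $\Pi$ is divisible by
the square of the Euler class of that component. Its contribution is therefore zero. An isolated fixed
point contributes only if its weights $w_i$ satisfy no nontrivial linear relation with integer
coefficients bounded by $4n$.

At such a point we may assume that $|w_1|>|w_i|$ for $i\geq2$. The component of the fixed set of
$\Z/w_1$ through it is a surface with complex normal bundle, hence a sphere. The other pole has oriented
weights $-w_1$ and $w_i+d_iw_1$, $i\geq2$, with $d_i\in\Z$. At both poles the squares of the weights add
up to $-2e$. This gives
\[
\sum d_i^2\leq4n,\qquad w_1\sum d_i^2+2\sum d_iw_i=0.
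\]
So all $d_i$ vanish, and the contributions of the two poles cancel.
\end{rem}

\end{document}
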